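\documentclass[preprint]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pa}[1]{[\![#1]\!]}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Quantum hydrodynamics of a dilute dipolar Bose gas with an error bound independent of the size of the system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum hydrodynamic (QHD) equations follow from the many-particle Schr\"odinger equation as an infinite chain, and the usual truncations of this chain come with no error estimate. We close the chain with a proved error for a three-dimensional Bose gas of aligned dipoles. The pair potential is fixed and consists of a repulsive core and a $1/r^{3}$ tail. A three-particle repulsion may also be present. The dipole moment must lie below a constant set by the short-range shape of the potential, but it does not tend to zero, so the dipolar force is of the same order as the pressure. We show that the exact concentration and current follow any smooth vacuum-free solution of the dipolar QHD equations. The coupling constant is given by the scattering length of the whole anisotropic potential. The error is a power of the gas parameter and does not depend on the number of particles or on the volume. The result therefore reaches from the Gross--Pitaevskii regime, where the Bohm potential is important, to the thermodynamic limit, where it gives the nonlocal Euler equations, including flows with vorticity. Bose--Einstein condensation is not assumed.
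\end{abstract}

\maketitle

\section{Introduction}

A dilute gas of aligned dipoles is usually described by the Gross--Pitaevskii (GP) equation with a contact term and a dipole--dipole term \cite{YiYou,Goral,Lahaye}. Monte Carlo calculations indicate that the contact term must contain a scattering length which depends on the dipole moment \cite{Ronen}. Large clouds are described by the hydrodynamic form of this equation without the Bohm potential \cite{ODell}.

The many-particle QHD method \cite{AK08,Andreev} obtains such equations from the microscopic Schr\"odinger equation. The short-range force is expanded in the interaction radius, the two-particle concentration is calculated for independent particles, and the dipoles are treated in the self-consistent field approximation. This gives the Born coupling constant $\int U\,d\mathbf r$. The errors of these steps are not estimated. Later work adds further equations to the chain \cite{Andreev20}.

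Several rigorous results are known. The GP equation for repulsive short-range forces was derived in Ref.~\cite{ESY10}, and its three-particle analogue in Ref.~\cite{TV}. Triay \cite{Triay} derived the time-dependent dipolar equation for potentials $N^{3\beta-1}w(N^{\beta}x)$ with $\hat w\ge0$ and $\beta<3/8$, where the Born approximation holds. The compressible Euler equations were derived for short-range forces in Refs.~\cite{CSWZ,CSZ}. There the ratio $\eps$ of the healing length to the size of the system tends to zero very slowly, and Ref.~\cite{CSZ} lists a polynomial relation between $\eps$ and $1/N$ as an open problem. The derivation at fixed density in Ref.~\cite{NY} concerns fermions and rests on unproved assumptions about the dynamics. We know of no published derivation for a dipolar gas that is much larger than its healing length.

Here we give such a derivation. The potential is fixed, and the only small parameter is the gas parameter. There are two obstacles. First, a small excess energy controls the stress only through its square root, because pair correlations can oscillate. We remove these oscillations by a correction to the virial. Second, the dipolar potential is partly attractive and not integrable, so it acts on every scale between the core and the box. We show that its fluctuating part is bounded linearly by the excess energy.

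Some of our tools are borrowed. The relative energy method goes back to Ref.~\cite{Brenier}; see Ref.~\cite{GP} for many-particle quantum systems and Ref.~\cite{BGL} for the treatment of the Bohm potential. We use Dyson's lemma \cite{Dyson} and the cell method of Lieb and Yngvason \cite{LY}. Pair correlations were switched off near a third particle in Ref.~\cite{ESY06}. Smearing particles over the distance to their neighbours is familiar from Coulomb systems \cite{Serfaty}.

\section{General structure of the equations and the main result}

Consider $N$ bosons of mass $m$ in a periodic cube of side $L$, with mean concentration $n_0=N/L^3$. The pair potential is $(\hbar^2/mr_0^2)V(x/r_0)$, where
\begin{equation}
V=v+\lambda w,\qquad w(x)=K(x):=\frac{1-3x_3^2/|x|^2}{|x|^3}\quad\text{for }|x|\ge1 .
\end{equation}
The core $v\ge0$ is smooth and radial, vanishes for $|x|\ge1$, and has $v(0)>0$. The function $w$ is smooth and even. The square of the dipole moment is $\lambda\hbar^2r_0/m$.

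We also allow a three-particle potential $(\hbar^2/mr_0^2)V_3$, a function of three positions divided by $r_0$. It is smooth, symmetric, translation invariant and nonnegative, and vanishes if any two of its arguments are more than $1$ apart. It is either identically zero or positive when its arguments coincide.

We measure lengths in units of $L$ and energies in units of $\hbar^2n_0r_0/m$, and put
\begin{equation}
\sigma=\frac{r_0}{L},\qquad \eta=n_0r_0^3=N\sigma^3,\qquad \eps=(N\sigma)^{-1/2}.
\end{equation}
Thus $\eta$ is the gas parameter and $\eps$ is of the order of the healing length divided by $L$. With $P_j=-i\eps\nabla_j$ and $r_{ij}=x_i-x_j$, the Schr\"odinger equation on the unit torus reads
\begin{equation}\label{schr}
i\eps\partial_t\Psi=\Big(H_0+\sum_jV_{\rm ext}(x_j,t)\Big)\Psi,\qquad
H_0=\sum_j\frac{P_j^2}{2}+\frac1N\sum_{i<j}V_T(r_{ij})+\frac1\eta\sum_{i<j<k}V_3 ,
\end{equation}
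where the arguments of $V_3$ are $x_i/\sigma,x_j/\sigma,x_k/\sigma$. We write $v^\sigma(x)=\sigma^{-3}v(x/\sigma)$, and likewise for $w$ and $V$. On the cell centred at the origin, $V_T=v^\sigma+\lambda(K_T+w^\sigma-K)$. Here $K_T$ is the periodic dipolar kernel, with zero mean and Fourier coefficients $4\pi(p_3^2/|p|^2-1/3)$. It differs from the principal value of $K$ by a smooth function. The external potential is smooth, and $\Psi$ is smooth, symmetric and normalized.

Let $\nu=|\Psi|^2$ and $\mathcal J=\re(\bar\Psi P\Psi)$ be the density and current in configuration space. The concentration $n(x,t)$ and the current $J(x,t)$ are their one-particle marginals, so $\int n=1$ and $\partial_tn+\dv J=0$. Let $X$ be a vector field on configuration space such that $X$ and $\dv X$ are Lipschitz. The momentum balance is
\begin{equation}\label{mom}
\frac{d}{dt}\int X\cdot\mathcal J=\int\Big\{\partial_tX\cdot\mathcal J+\partial_aX_b\re(\overline{P_a\Psi}P_b\Psi)
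+\frac{\eps^2}{4}\nabla\dv X\cdot\nabla\nu-\nu\,X\cdot\nabla\mathcal U\Big\},
\end{equation}
where $\mathcal U$ is the total potential energy. For $X=(u(x_1),\dots,u(x_N))$ this is the weak form of the exact, unclosed Euler equation of Ref.~\cite{Andreev}.

Let $f$ solve $(-\Delta+V)f=0$ with $f\to1$ at infinity (Lemma~\ref{scat} below), and put
\begin{equation}
g=\lim_{r\to\infty}\int_{|x|<r}Vf .
\end{equation}
The scattering length is $a_s=r_0g/4\pi$. The closed equations are
\begin{equation}\label{qhd}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_tu+(u\cdot\nabla)u+\nabla(Q+\Phi+V_{\rm ext})=\Gamma,
\end{equation}
\begin{equation}
Q=-\frac{\eps^2}{2}\frac{\Delta\sqrt\rho}{\sqrt\rho},\qquad \Phi=g\rho+\lambda K_T*\rho .
\end{equation}
For $\Gamma=0$ these are the QHD equations. We keep a residual force $\Gamma$ in order to include approximate solutions. In particular, a solution of the Euler equations without the Bohm potential has $\Gamma=\nabla Q=O(\eps^2)$.

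Brackets $\langle\cdot\rangle$ denote averages with the weight $\nu$, and
\[
\pa{A}=N^{-2}\Big\langle\sum_{i<j}A_{ij}\Big\rangle,\qquad
\mathcal V_3=N^{-2}\sigma^{-3}\Big\langle\sum_{i<j<k}V_3\Big\rangle .
\]
Put $\zeta=\frac12\ln\rho$ and $\Pi=P-u+i\eps\nabla\zeta$. The relative energy per particle is
\begin{equation}\label{E}
E=\frac1{2N}\sum_j\|\Pi_j\Psi\|^2+\pa{V_T}+\mathcal V_3-\int\Phi n+\frac12\int\Phi\rho .
\end{equation}
If $n=\rho$ and $J=\rho u$, this is the exact energy minus the hydrodynamic energy.

\begin{theorem}
There is $\lambda_0>0$, depending only on $v$ and $w$, with the following property. Let $0\le\lambda\le\lambda_0$ and $\eps\le1$. Let $(\rho,u)$ be a smooth solution of Eqs.~\eqref{qhd} on $[0,t_*]$ with $\rho>0$ and $\int\rho=1$. If $\eta\le\eta_0$ and $E(0)\le1$, then for $0\le t\le t_*$
\begin{equation}\label{main}
|E(t)|+\|n-\rho\|_{L^1}^2+\|J-\rho u\|_{L^1}^2\le C\Big(|E(0)|+\eta^{1/80}+\sup|\Gamma|^2\Big).
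\end{equation}
The constants $C$ and $\eta_0$ depend only on the interaction potentials, $t_*$, $\inf\rho$, $\sup|\nabla V_{\rm ext}|$, and the $C^4$ norms of $\rho$ and $u$. They do not depend on $N$ or $\eps$.
\end{theorem}

Since $\eta=(N\eps^3)^{-2}$, the only requirement is that a healing volume contain many particles. In particular, $L\to\infty$ may be taken first, at fixed $n_0$. States with small $E(0)$ are constructed in Sec.~\ref{init}.

Below, $\lesssim$ and $O(\cdot)$ hide constants of the kind allowed in the theorem. The letter $C_0$ denotes constants depending only on $v$ and $w$. We fix a smooth radial function $0\le\theta\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and write $\theta_r=\theta(\cdot/r)$.

\section{Short-range interaction of two particles}

\begin{lemma}\label{scat}
For small $\lambda$, the equation $(-\Delta+V)f=0$ has an even solution with $C_0^{-1}\le f\le1$ and $|\nabla^p(f-1)|\lesssim(1+|x|)^{-1-p}$ for each $p\ge0$. The limit $g$ exists, and $C_0^{-1}\le g\le C_0$.
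\end{lemma}

\begin{proof}
The kernel of $G=(-\Delta+v)^{-1}$ lies between $0$ and $1/4\pi|x-y|$. Hence $G$ maps functions of size $(1+|x|)^{-4}$ to functions of size $(1+|x|)^{-1}$. The solution for $\lambda=0$ is $f_0=1-Gv>0$. It satisfies $1-f_0=(4\pi|x|)^{-1}*(vf_0)\gtrsim(1+|x|)^{-1}$.

Let $w_1$ be smooth, even and equal to $-|x|^2K/6$ for $|x|\ge1$, where then $\Delta w_1=K$. The function $w_2=-w_1+G(vw_1+w-\Delta w_1)$ is $O((1+|x|)^{-1})$ and solves $(-\Delta+v)w_2=w$. The equation
\[
f=f_0-\lambda w_2-\lambda G\big(w(f-1)\big)
\]
is a contraction in the norm $\sup(1+|x|)|f-1|$. It gives $f-f_0=O(\lambda/(1+|x|))$, and hence both bounds on $f$. The bounds on derivatives follow from interior elliptic estimates in balls of radius $(1+|x|)/2$. Finally, $K$ has zero spherical means, so $g=\int_{|x|<1}V+\int V(f-1)=\int vf_0+O(\lambda)$.
\end{proof}

For a length $\ell\ge\sigma$ define the following functions of the relative coordinate $r$:
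\[
F=1+\theta_\ell\big(f(r/\sigma)-1\big),\quad \beta=\frac{\nabla F}{F},\quad V_\ell=V^\sigma\theta_\ell,\quad U=V_\ell-\frac{\Delta F}{\sigma F}.
\]
Then $|\beta|\lesssim\sigma(\sigma+|r|)^{-2}$. The soft potential $U$ is supported in $\ell\le|r|\le2\ell$. Since $\int UF=\int V_\ell F$, it satisfies
\begin{equation}\label{U}
|U|+\ell|\nabla U|\lesssim\ell^{-3},\qquad \int U=g+O(\sigma/\ell).
\end{equation}

A flow with velocity gradient $M_{ab}=\partial_au_b$ gives a close pair the relative velocity $(Mr)_b=r_aM_{ab}$. We correct this field so that it expands the measure $f^2dr$ at a constant rate. Put
\[
Y_0(x)=-\frac{x}{f^2(x)}\int_0^1\tau^2\,(Mx\cdot\nabla f^2)(\tau x)\,d\tau,\qquad
Y(r)=\sigma\theta_\ell(r)Y_0(r/\sigma),\qquad Z=Mr+Y .
\]
Here $(Mx\cdot\nabla f^2)(\tau x)$ is the function $Mx\cdot\nabla f^2$ evaluated at $\tau x$. The field $Y$ is odd and linear in $M$. For bounded $M$, Lemma~\ref{scat} gives $|\nabla^pY|\lesssim\sigma(\sigma+|r|)^{-p}$.

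By construction, $\dv(f^2Y_0)=-Mx\cdot\nabla f^2$. Therefore $\Xi=\dv Z+2Z\cdot\beta$ equals $\tr M$ for $|r|\le\ell$, as it also does for $|r|\ge2\ell$. In between,
\begin{equation}\label{Xi}
|\nabla\Xi|\lesssim\sigma/\ell^2 .
\end{equation}

\begin{lemma}\label{vir}
For smooth $\psi(r)$, with $\nu=|\psi|^2$ and $\gamma=\nabla\psi-\beta\psi$,
\begin{align}
&\int\Big\{(M_{ab}+M_{ba})\beta_a\partial_b\nu-2M_{ab}\beta_a\beta_b\nu
+2\partial_aY_b\re(\partial_a\bar\psi\partial_b\psi)+\tfrac12\nabla\dv Y\cdot\nabla\nu-\sigma\nu Z\cdot\nabla V_\ell\Big\}\nonumber\\
&\qquad=\int\Big\{2\partial_aY_b\re(\bar\gamma_a\gamma_b)+\nabla\Xi\cdot\re(\bar\psi\gamma)-\sigma\nu Z\cdot\nabla U\Big\}.\label{virial}
\end{align}
\end{lemma}

\begin{proof}
Insert
\[
\re(\partial_a\bar\psi\partial_b\psi)=\re(\bar\gamma_a\gamma_b)+\tfrac12(\beta_a\partial_b\nu+\beta_b\partial_a\nu)-\beta_a\beta_b\nu .
\]
The first two terms on the left of Eq.~\eqref{virial} then appear with $\partial_aZ_b$ in place of $M_{ab}$. The field $\beta$ is a compactly supported gradient, so integration by parts gives
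\[
\int\big\{(\partial_aZ_b+\partial_bZ_a)\beta_a\partial_b\nu-2\partial_aZ_b\beta_a\beta_b\nu\big\}
=\int\big\{\nabla(Z\cdot\beta)\cdot\nabla\nu-\nu\beta\cdot\nabla\Xi+\nu Z\cdot\nabla(\dv\beta+|\beta|^2)\big\}.
\]
Indeed, both sides equal
\[
-\int\nu\big\{\beta\cdot\Delta Z+\beta\cdot\nabla\dv Z+2\partial_aZ_b(\partial_a\beta_b+\beta_a\beta_b)\big\}.
\]
It remains to use $\nabla\dv Y=\nabla\dv Z$, $\dv\beta+|\beta|^2=\Delta F/F$, and $\re(\bar\psi\gamma)=\frac12\nabla\nu-\beta\nu$.
\end{proof}

Without $Y$, the term with $\nabla\Xi$, which is linear in $\gamma$, would have a coefficient of order one. This is the square-root obstacle mentioned in the Introduction.

We call an even Lipschitz kernel $\kk$, supported in $|x|\le1/4$, \emph{standard} if
\[
|\kk|+(\sigma+|x|)|\nabla\kk|\lesssim(\sigma+|x|)^{-3},\qquad \sup_r\Big|\int_{|x|<r}\kk\Big|\lesssim1 .
\]
These size, smoothness and cancellation conditions imply that convolution with $\kk$ is bounded on $L^2$, uniformly in $\sigma$ (Ref.~\cite{Grafakos}, Theorem 5.4.1). The kernels $w^\sigma\theta_\ell$, $V_\ell$ and $x_a\partial_bV_\ell$ are standard; for the last one, integrate by parts. Multiplication by $\theta_r$ with $r\gtrsim\sigma$ preserves the class.

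Fix $\kappa\in(0,1/4)$ such that $v\ge v(0)/2$ for $|x|\le4\kappa$. Part (a) of the next lemma is a form of Dyson's lemma.

\begin{lemma}\label{dyson}
Let $\Omega$ be a convex set containing the ball $|x|\le\kappa\sigma/2$, and let
\[
q(\psi)=\int_\Omega\big(\sigma^{-1}|\nabla\psi|^2+v^\sigma|\psi|^2\big).
\]
(a) If $\omega\ge0$ is radial, then $\int_\Omega\omega|\psi|^2\lesssim(\sigma^3\sup\omega+\int\omega)\,q(\psi)$.

\noindent(b) If $\Omega$ is a ball centred at $0$ and $\kk$ is standard with support in $\Omega$, then $|\int\kk|\psi|^2|\lesssim q(\psi)$.
\end{lemma}

\begin{proof}
On a ray with direction $e$, let $q_e=\int(\sigma^{-1}|\partial_r\psi|^2+v^\sigma|\psi|^2)r^2dr$. For $\kappa\sigma/4\le r_1\le\kappa\sigma/2\le r$, the Schwarz inequality gives $|\psi(re)-\psi(r_1e)|^2\lesssim q_e$. Averaging over $r_1$ yields $|\psi(re)|^2\lesssim q_e$. For $r<\kappa\sigma/2$ we use $\sigma^{-3}\lesssim v^\sigma$. Integration over $e$ proves (a).

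For (b), write $\kk=\dv B$ with $B=(x/4\pi|x|^3)*\kk$. We claim that $|B(x)|\lesssim(\sigma+|x|)^{-2}$. This is immediate for $|x|\le\sigma$, and for the part $|y|>|x|/2$ of the convolution. On $|y|\le|x|/2$, replace the Coulomb field by its value at $y=0$ and use the cancellation condition. The remainder is $O(|x|^{-3}\int_{|y|<|x|}|y||\kk|)=O(|x|^{-2})$.

Now integrate by parts in $\Omega$. The surface term is $O(q)$ by the bound on rays. The volume term is at most $2(\sigma\int_\Omega|B|^2|\psi|^2)^{1/2}q^{1/2}$, which is $O(q)$ by (a).
\end{proof}

\section{Dipole--dipole interaction of close particles}

Summing absolute values of the dipolar potential would lose a logarithm. To avoid this, we smear each particle over its own radius $\varrho_i$. Let $\mu_i$ be a fixed smooth nonnegative bump of unit mass, centred at $x_i$ and rescaled to have support of radius $\varrho_i/4$. For a set $A$ of particles put $\mu_A=\sum_{i\in A}\mu_i$.

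\begin{lemma}\label{cz}
Let $\kk$ be standard, $|c_i|\lesssim1$, and $\varrho_{ij}=\max(\varrho_i,\varrho_j)$. Suppose that $|c_{ij}-c_i|\lesssim|r_{ij}|$ when $|r_{ij}|>\varrho_{ij}$, and that $|c_{ij}\kk(r_{ij})|\lesssim\varrho_{ij}^{-3}$ otherwise. Then
\[
\Big|\sum_{i,j\in A,\ i\ne j}c_{ij}\kk(r_{ij})\Big|\lesssim\|\mu_A\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $c_{ii}=0$ and $I_{ij}=\int\mu_i(\kk*\mu_j)$. The $L^2$ bound gives $|\sum c_iI_{ij}|\lesssim\|\mu_A\|_2^2$.

In the convolution $\kk*\mu_j(x)$, subtract $\mu_j(x)$ on $|y|<\varrho_j$ and use the cancellation condition. This gives $|\kk*\mu_j|\lesssim\varrho_j^{-3}$, and by symmetry $|I_{ij}|\lesssim\varrho_{ij}^{-3}$. For $|r_{ij}|>\varrho_{ij}$, the gradient bound gives $|I_{ij}-\kk(r_{ij})|\lesssim\varrho_{ij}|r_{ij}|^{-4}$. So in all cases
\[
|c_{ij}\kk(r_{ij})-c_iI_{ij}|\lesssim\iint\mu_i(x)\mu_j(y)\Big\{\frac{\varrho_{ij}}{(\varrho_{ij}+|x-y|)^4}+\frac1{|x-y|^2}\Big\}.
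\]
The second kernel is integrable on the torus, so its contribution is $O(\|\mu_A\|_2^2)$. For the first, we may assume $\varrho_j\le\varrho_i$. The sum over $j$ is then $O(\int\mu_i\mu_A^*)$, where $\mu_A^*$ is the Hardy--Littlewood maximal function. Sum over $i$ and use $\|\mu_A^*\|_2\lesssim\|\mu_A\|_2$.
\end{proof}

Let $\sigma\le\ell\le10^{-4}$ and $R=300\ell$. For a close pair, let $y_{ij}$ be its midpoint and $D_{ij}$ the distance from $y_{ij}$ to the nearest third particle. Put
\begin{equation}\label{chi}
\chi_{ij}=\big(1-\theta(D_{ij}/R)\big)\,1(|r_{ij}|\le2\ell),\qquad \chi_j=\sum_{k\ne j}\chi_{jk}.
\end{equation}
A pair with $\chi_{ij}>0$ is called \emph{isolated}. All other particles are at least $R-\ell$ away from its members, so $\chi_j\le1$. In the coordinates $(r_{ij},y_{ij})$, the weight $\chi_{ij}$ is independent of $r_{ij}$ on the ball $|r_{ij}|\le2\ell$.

Let $d_j$ and $s_j$ be the distances from $x_j$ to its nearest and second-nearest neighbours. A particle with $s_j\le25\ell$ is called \emph{crowded}. From now on $A$ is the set of crowded particles. We take $\varrho_j=\max(s_j,\kappa\sigma)$ for $j\in A$, and $\varrho_j=25\ell$ otherwise. Define
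\[
\mathcal C=N^{-2}\|\mu_A\|_2^2,\qquad
\mathcal D=\frac{\eps^2}{N}\sum_j\int1(d_j\le R)(1-\chi_j)\big|\nabla_j|\Psi|\big|^2+\pa{(1-\chi)v^\sigma}.
\]

\begin{lemma}\label{crowd}
Let $\kk$ be standard with support in $|x|\le2\ell$, and let $|c|+|\nabla c|\lesssim1$. Then
\[
\langle\mathcal C\rangle+\big|\pa{(1-\chi_{ij})\,c(y_{ij})\,\kk(r_{ij})}\big|\lesssim\mathcal D .
\]
For $c=1$ and $\kk=w^\sigma\theta_\ell$ the constant depends only on $v$ and $w$. The statement also holds if all $\chi_{ij}$ are replaced by zero on both sides.
\end{lemma}

\begin{proof}
Note that $\eps^2/N=N^{-2}\sigma^{-1}$, so $\mathcal D$ is normalized like $N^{-2}$ times the form $q$. Crowded particles belong to no isolated pair.

\emph{Overlaps.} Let $i,j\in A$ with $\varrho_j\le\varrho_i$. If the supports of $\mu_i$ and $\mu_j$ meet, then $|r_{ij}|\le\varrho_i/2$ and $\int\mu_i\mu_j\lesssim\varrho_i^{-3}$. If $\varrho_i=s_i$, there is at most one such $j\ne i$. If $\varrho_i=\kappa\sigma$, the term is $O(v^\sigma(r_{ij}))$. So the bound on $\langle\mathcal C\rangle$ follows once we show $N^{-2}\langle\sum_{j\in A}\varrho_j^{-3}\rangle\lesssim\mathcal D$.

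\emph{Regular particles.} Let $k$ be the nearest neighbour of $j\in A$. Let $\tau$ be the distance from $x_k$ to the closest particle other than $j$ and $k$. We call $j$ regular if $d_j\le4\tau$; then $\tau/2\le s_j\le5\tau$. If $\tau<\kappa\sigma$, we have $\varrho_j^{-3}\lesssim v^\sigma(r_{jk})$.

Otherwise $\kappa\sigma\le\tau\le50\ell$. Fix all particles except $j$. The positions $x_j$ which have $k$ as nearest neighbour and satisfy $|r_{jk}|\le4\tau$ form a convex set. It contains the ball of radius $\tau/2$ about $x_k$, and the sets for different $k$ are disjoint. On each of them $d_j\le s_j\le250\ell$, so $\chi_j=0$. Lemma~\ref{dyson}(a), with $\psi=|\Psi|$ and $\omega=\tau^{-3}1(|x|\le4\tau)$, now bounds the contribution of the regular particles by $O(\mathcal D)$.

\emph{Irregular particles.} If $j$ is not regular, then $d_k<d_j/4$ and $s_k\le d_j$. Passing repeatedly to the nearest neighbour, we reach a regular crowded particle $l$ with $s_l\le d_j$ and $|r_{jl}|\le4d_j/3$. If $d_j\le\kappa\sigma$, the term $\varrho_j^{-3}$ is again bounded by the potential energy. Otherwise $d_j\ge\varrho_l$. The balls of radius $d_j/2$ about the points $x_j$ are disjoint. Hence, for a given $l$, each dyadic range of $d_j$ contains boundedly many $j$. Their total contribution is at most $\sum d_j^{-3}\lesssim\varrho_l^{-3}$. This proves $\langle\mathcal C\rangle\lesssim\mathcal D$.

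\emph{The pair sum.} Put $\theta_{ij}=\theta(10r_{ij}/D_{ij})$, which equals $1$ for isolated pairs. Then
\[
(1-\chi_{ij})\kk=(1-\chi_{ij})\theta_{ij}\kk+(1-\theta_{ij})\kk .
\]
For the first term, fix $y_{ij}$ and the other particles, and apply Lemma~\ref{dyson}(b) in the ball $|r_{ij}|\le\min(2\ell,D_{ij}/5)$. If this radius is below $\kappa\sigma/2$, use $|\kk|\lesssim v^\sigma$ instead. In this ball $i$ and $j$ are mutual nearest neighbours, so $\chi_i=\chi_j=\chi_{ij}$ and no kinetic energy is used twice. The sum is $O(\mathcal D)$.

If the second term is nonzero, then $D_{ij}\le10|r_{ij}|$, and so $s_i,s_j\le11|r_{ij}|\le22\ell$. Thus $i,j\in A$ and $|\kk(r_{ij})|\lesssim\varrho_{ij}^{-3}$. If $|r_{ij}|>\varrho_{ij}$, then $D_{ij}\le3|r_{ij}|/2$ and $\theta_{ij}=0$. Lemma~\ref{cz} applies with $c_i=c(x_i)$ and gives $O(\mathcal C)$.

The same proof works with $\chi=0$.
\end{proof}

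The case $\chi=0$ gives a priori bounds. Let
\[
\mathcal T=N^{-1}\sum_j\|P_j\Psi\|^2+\pa{v^\sigma}+\mathcal V_3 .
\]
With $\ell=10^{-4}$, the lemma shows that the dipolar part of $\pa{V_T}$ is at most $C_0\lambda(\mathcal T+1)$ in absolute value. For small $\lambda$ it follows that $\mathcal T\lesssim1+\langle H_0\rangle/N$.

Definition \eqref{E} gives $\langle H_0\rangle/N\le E+O(1+\mathcal T^{1/2})$, so $\mathcal T(0)\lesssim1$. Moreover, $\frac{d}{dt}\langle H_0\rangle/N=-\int J\cdot\nabla V_{\rm ext}=O(\mathcal T^{1/2})$. Therefore
\begin{equation}\label{T}
\mathcal T\lesssim1\qquad\text{on }[0,t_*].
\end{equation}

We now fix the scales:
\begin{equation}
\delta=\eta^{1/80},\qquad R=300\ell=(\delta/N)^{1/3},\qquad h_0\simeq R/\delta,\qquad h_1\simeq R/\delta^2 .
\end{equation}
The numbers $1/h_0$ and $1/h_1$ are chosen to be integers. Since $N^{-1/3}=\eps\eta^{1/6}$, we have
\begin{equation}\label{scales}
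N\ell^3\simeq\delta,\quad Nh_0^3\simeq\delta^{-2},\quad Nh_1^3\simeq\delta^{-5},\quad
\sigma/\ell\lesssim\delta^{26},\quad h_1\le h_1/\eps\lesssim\delta^{35/3}.
\end{equation}
The kernels $R^{-3}\theta_R$, $\ell^{-1}(\sigma+|x|)^{-2}\theta_{2\ell}$ and $\sigma(\sigma+|x|)^{-4}\theta_{2\ell}$ are standard. Lemma~\ref{crowd} with $\chi=0$ and Eq.~\eqref{T} therefore give
\begin{equation}\label{ap}
\langle\mathcal C\rangle\lesssim1,\quad \pa{\theta_R}\lesssim R^3,\quad
\pa{(\sigma+|r|)^{-2}\theta_{2\ell}}\lesssim\ell,\quad
\pa{|\beta|}\lesssim\sigma\ell,\quad \pa{|\beta|^2}\lesssim\sigma .
\end{equation}

\section{Pressure and self-consistent dipolar field}

Let $N_\Lambda$ be the number of particles in a cube $\Lambda$. In cubes much smaller than the healing length, the particles are nearly uniformly distributed.

\begin{lemma}\label{mix}
Consider $O(h^{-3})$ cubes $\Lambda$ of side $h\le5h_1$ with bounded overlap. Let $O_\Lambda$ be a symmetric function of the positions of the particles in $\Lambda$, with $|O_\Lambda|\lesssim\delta^{-8}h^3$. Let $\bar O_\Lambda(N_\Lambda)$ be its mean over $N_\Lambda$ independent uniformly distributed points. Then $\sum_\Lambda|\langle O_\Lambda-\bar O_\Lambda\rangle|\lesssim\delta$.
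\end{lemma}

\begin{proof}
Fix the labels of the particles in $\Lambda$ and the positions of the others. Then $\Psi$ becomes a function $\psi$ on $\Lambda^{N_\Lambda}$. Its part $\psi_\perp$ orthogonal to the constants satisfies $\|\psi_\perp\|\le(h/\pi)\|\nabla\psi\|$ in every dimension. Also
\[
\Big|\int(O_\Lambda-\bar O_\Lambda)|\psi|^2\Big|\le6\sup|O_\Lambda|\,\|\psi\|\,\|\psi_\perp\|.
\]
By the Schwarz inequality and Eq.~\eqref{T}, the total is $O(\delta^{-8}(h/\eps)(Nh^3)^{1/2})=O(\delta^{7/6})$.
\end{proof}

A set of diameter $25\ell$ contains at most two particles that are not crowded. So there is an absolute constant $C_1$ such that, in a cube of side at least $R$ with $N_\Lambda>C_1|\Lambda|/R^3$, at least half of the particles are crowded. We call such a cube \emph{full}. The Schwarz inequality gives
\begin{equation}\label{full}
N_\Lambda^2/|\Lambda|\lesssim\|\mu_{A\cap\Lambda}\|_2^2\qquad\text{for full }\Lambda .
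\end{equation}
The sum of the right-hand side over cubes with bounded overlap is $O(N^2\mathcal C)$.

Let $U_0$ be constant on the ball $|r|\le2\ell$ and zero outside, with $\int U_0=g$. There are at most $N/2$ isolated pairs, so $\pa{\chi U_0}\lesssim1/\delta$. Suppose $\omega$ is supported in this ball, with $|\omega|\lesssim\ell^{-3}$ and $\int\omega=\alpha g+O(\sigma/\ell)$. Both $\omega$ and $\alpha$ may depend on $y_{ij}$. The $L^1$ Poincar\'e inequality for $\nu$ in the variable $r_{ij}$ gives
\begin{equation}\label{soft}
\pa{\chi\omega}=\pa{\chi\alpha U_0}+O\Big(\frac{\sigma}{\ell\delta}+\frac1{N\ell^2\eps}\Big)=\pa{\chi\alpha U_0}+O(\delta).
\end{equation}

Let $\mu=N^{-1}\sum_j\delta_{x_j}$ be the empirical measure, and let $\hat\rho$ be its average over the cubes of the grid of side $h_0$. For a function $\alpha$ define
\[
W[\alpha]=\pa{\chi_{ij}\alpha(y_{ij})U_0}-g\int\alpha\rho n+\frac g2\int\alpha\rho^2 .
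\]

\begin{lemma}\label{W}
If $\alpha\ge0$ and $|\alpha|+|\nabla\alpha|\lesssim1$, then $W[\alpha]\ge-O(\delta)$. Moreover,
\[
\langle\|\hat\rho-\rho\|_2^2\rangle\le C_0\big(W[1]+\langle\mathcal C\rangle\big)+O(\delta).
\]
\end{lemma}

\begin{proof}
In each cube $\Lambda$ of the grid, replace $\alpha$ by its minimum $\alpha_\Lambda$ and $\rho$ by its mean $\rho_\Lambda$. This lowers $W$ up to an error $O(h_0)$. Put $z=N_\Lambda/Nh_0^3$, so that $\Lambda$ is full when $z>C_1/\delta$.

If $\Lambda$ is not full, keep only the pairs whose midpoint is more than $2R$ from its boundary. The sum $N^{-2}\sum\chi_{ij}U_0$ over these pairs depends only on the particles in $\Lambda$, and is $O(\delta^{-2}h_0^3)$. By Lemma~\ref{mix} we may replace it by its mean.

For uniformly distributed points, $\chi_{ij}=1$ for such a pair with probability at least $e^{-C_2\delta z}$, where $C_2$ is an absolute constant. So the mean is at least
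\[
\tfrac g2h_0^3\,z\big(z-O(\delta^2)\big)\big(1-O(\delta)\big)e^{-C_2\delta z}.
\]
The term linear in $z$ contributes $O(\delta^2)$ in total, since $\sum h_0^3z=1$. For $0\le z\le C_1/\delta$,
\[
(1-O(\delta))z^2e^{-C_2\delta z}-2z\rho_\Lambda+\rho_\Lambda^2\ge C_0^{-1}(z-\rho_\Lambda)^2-O(\delta).
\]
When $z$ exceeds a fixed multiple of $\sup\rho$, this holds because the exponential is at least $e^{-C_1C_2}$. For smaller $z$ the exponential is $1-O(\delta)$.

In full cubes we drop the positive terms. By Eq.~\eqref{full}, $\sum_{\rm full}h_0^3z^2\le C_0\mathcal C$. Hence $\sum_{\rm full}h_0^3z\lesssim\delta\mathcal C$, so the negative term is $O(\delta)$ on average by Eq.~\eqref{ap}. The same bound controls $\int(\hat\rho-\rho)^2$ over the full cubes.
\end{proof}

We split the pair potential as
\begin{equation}\label{split}
V_T=V_\ell+\lambda w_{\rm mid}+\lambda w_{\rm far},\qquad
w_{\rm mid}=K(\theta_{h_1}-\theta_\ell),\qquad w_{\rm far}=K_T-K\theta_{h_1}.
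\end{equation}
For a kernel $\kk$, write $\kk^u(x,y)=(u(x)-u(y))\cdot\nabla\kk(x-y)$. For a kernel $\mathsf h(x,y)$, put
\[
\mathcal F[\mathsf h]=\frac12\Big\langle\iint\mathsf h\,d(\mu-\rho)\,d(\mu-\rho)\Big\rangle .
\]

\begin{lemma}\label{tail}
We have
\[
|\pa{w_{\rm mid}}|\le C_0\langle\mathcal C\rangle+O(\delta),\qquad
|\mathcal F[w_{\rm far}]|\le C_0\langle\|\hat\rho-\rho\|_2^2\rangle+O(\delta).
\]
The same bounds hold for $w_{\rm mid}^u$ and $w_{\rm far}^u$, with constants depending on $u$.
\end{lemma}

\begin{proof}
Both $w_{\rm mid}$ and $w^u_{\rm mid}$ are finite sums of kernels $c(x,y)\kk(x-y)$. Here $c$ is bounded and Lipschitz, and $\kk$ is $w_{\rm mid}$ or $x_a\partial_bw_{\rm mid}$. In each case $\kk$ is standard, is supported in $\ell\le|x|\le2h_1$, and has zero integral.

For a cube $\Lambda'$ of the grid of side $h_1$, let $\Lambda$ be the concentric cube of side $5h_1$. Put
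\[
O_\Lambda=N^{-2}\sum_{x_i\in\Lambda'}\ \sum_{j\ne i}c(x_i,x_j)\kk(r_{ij}).
\]
This depends only on the particles in $\Lambda$.

If $\Lambda$ is not full, then $|O_\Lambda|\lesssim N^{-2}(h_1/R)^6\ell^{-3}\lesssim\delta^{-8}h_1^3$, and Lemma~\ref{mix} applies. Since $\int c(x,y)\kk(x-y)dy=O(h_1)$, the mean of $O_\Lambda$ is $O(h_1^4\delta^{-2})$. These means sum to $O(\delta)$.

If $\Lambda$ is full, apply Lemma~\ref{cz} to all particles in $\Lambda$, with $c_i=c(x_i,x_i)1(x_i\in\Lambda')$. The condition on close pairs holds because $|\kk|\lesssim\ell^{-3}$. The particles that are not crowded have smeared density $O(R^{-3})$. Their contribution to the squared norm is therefore $O(|\Lambda|R^{-6})$, which is $O(N_\Lambda^2/|\Lambda|)$. By Eq.~\eqref{full}, $|O_\Lambda|\lesssim N^{-2}\|\mu_{A\cap\Lambda}\|_2^2$. Summation gives the first bound.

The kernels $w_{\rm far}$ and $w_{\rm far}^u$ have gradients $O((h_1+|x-y|)^{-4})$. Replacing $\mu$ by $\hat\rho$ in $\mathcal F$ therefore costs $O(h_0/h_1)\langle\|\hat\rho\|_2^2+\|\rho\|_2^2\rangle$, where $h_0/h_1\simeq\delta$.

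Both kernels are bounded on $L^2$. For $w_{\rm far}$ this holds because it is a standard kernel plus a bounded one. For $w^u_{\rm far}$, expand $u(x)-u(y)$ to first order. This gives standard kernels multiplied by $\partial_au_b(x)$, and a remainder $O(|x-y|^{-2})$. The second bound follows.
\end{proof}

Finally, the zero spherical means of $K$ give, for smooth $\varphi$,
\begin{equation}\label{small}
|(K\theta_{h_1})*\varphi|\lesssim h_1\sup|\nabla\varphi| .
\end{equation}

\section{Structure of the relative energy}

For an isolated pair put $G_{jk}=\Pi_j+i\eps\beta(r_{jk})$. The kinetic tensor of particle $j$, with the zero-energy scattering correlation removed, is
\[
\Theta_j=(1-\chi_j)\re(\overline{\Pi_j\Psi}\otimes\Pi_j\Psi)+\sum_k\chi_{jk}\re(\overline{G_{jk}\Psi}\otimes G_{jk}\Psi).
\]
It is positive semidefinite. Define the excess energy
\[
\mathcal X=\frac1{2N}\sum_j\int\tr\Theta_j+\pa{(1-\chi)v^\sigma}+\mathcal V_3\ge0 .
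\]
We have $\eps|\nabla_j|\Psi||\le|\Pi_j\Psi|+\eps|\nabla\zeta||\Psi|$. By Eq.~\eqref{ap}, the mean fraction of particles with $d_j\le R$ is $O(NR^3)=O(\delta)$. Hence
\begin{equation}\label{DX}
\mathcal D\le4\mathcal X+O(\delta).
\end{equation}

Expanding $G_{jk}$, with derivatives taken in $x_j$, we find
\[
\re(\overline{G_{jk}^a\Psi}G_{jk}^b\Psi)-\re(\overline{\Pi_j^a\Psi}\Pi_j^b\Psi)
=-\frac{\eps^2}2(\beta_a\partial_b\nu+\beta_b\partial_a\nu)+\eps^2\beta_a\beta_b\nu+O(\eps^2|\beta|\nu).
\]
We add this for the two members of each pair, using that $\beta$ is odd and that $\nabla_i-\nabla_j=2\nabla_{r_{ij}}$. For any bounded Lipschitz matrix field $S$ we obtain
\begin{align}
\frac1N\sum_j\int S(x_j):\re(\overline{\Pi_j\Psi}\otimes\Pi_j\Psi)
&=\frac1N\sum_j\int S(x_j):\Theta_j+O(\delta)\nonumber\\
&\quad+\frac{\eps^2}N\sum_{i<j}\int\chi_{ij}\big\{(M_{ab}+M_{ba})\beta_a\partial_b\nu-2M_{ab}\beta_a\beta_b\nu\big\}.\label{kin}
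\end{align}
Here $M=S(y_{ij})$, and the derivatives are taken in $r_{ij}$. The term $O(\eps^2|\beta|\nu)$ and the replacement of $S(x_j)$ by $M$ both cost $O(\ell)$, by Eqs.~\eqref{T} and \eqref{ap}.

Take $S$ to be half the identity. After integration by parts, the last term in Eq.~\eqref{kin} is $-\pa{\chi\Delta F/\sigma F}$. Together with $\pa{\chi V_\ell}$ it gives $\pa{\chi U}$, which equals $\pa{\chi U_0}+O(\delta)$ by Eqs.~\eqref{U} and \eqref{soft}. Using Eqs.~\eqref{split} and \eqref{small}, we arrive at
\begin{equation}\label{Edec}
E=\mathcal X+W[1]+\lambda\Big\{\pa{(1-\chi)w^\sigma\theta_\ell}+\pa{w_{\rm mid}}+\mathcal F[w_{\rm far}]\Big\}+O(\delta).
\end{equation}
The diagonal terms in $\mathcal F[w_{\rm far}]$ are $O(1/N)$ and have been included in the error.

Put $\mathcal G=\mathcal X+W[1]+C_3\delta$. By Lemma~\ref{W} we can choose $C_3$ so that $\mathcal G\ge\mathcal X+\delta$. By Lemmas~\ref{crowd}, \ref{W} and \ref{tail} and Eq.~\eqref{DX}, the curly bracket in Eq.~\eqref{Edec} is at most $C_0\mathcal G+O(\delta)$ in absolute value. We now fix $\lambda_0$ so that, in addition to the earlier conditions, $C_0\lambda_0\le1/2$. Then
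\begin{equation}\label{coer}
\tfrac12\mathcal G-O(\delta)\le E\le\tfrac32\mathcal G+O(\delta),\qquad
\mathcal D+\langle\mathcal C\rangle+\langle\|\hat\rho-\rho\|_2^2\rangle\lesssim\mathcal G .
\end{equation}

The quantity $\mathcal G$ also controls the observables. Since $\re(\bar\Psi\Pi_j\Psi)=\re(\bar\Psi G_{jk}\Psi)$, the absolute value of this vector is at most $|\Psi|(\tr\Theta_j)^{1/2}$. Also $\|n-\langle\hat\rho\rangle\|_1\lesssim h_0\|\nabla n\|_1\lesssim h_0/\eps$. Therefore
\begin{equation}\label{obs}
\|J-nu\|_1^2+\|n-\rho\|_1^2\lesssim\mathcal G .
\end{equation}
The estimates of this section hold for every state with $\mathcal T\lesssim1$.

\section{Energy evolution and the quantum stress tensor}

Integration by parts in Eq.~\eqref{E} gives
\[
E=\langle H_0\rangle/N-\int u\cdot J+\int n\big(\tfrac12|u|^2-Q-\Phi\big)+\tfrac12\int\Phi\rho .
\]
We differentiate this using Eqs.~\eqref{mom} and \eqref{qhd}. Let $D_t=\partial_t+u\cdot\nabla$, and let $S$ be the symmetric part of $\nabla u$. Apart from the interaction and $\Gamma$, the result is
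\[
-\frac1N\sum_j\int S(x_j):\re\big(\overline{(P_j-u)\Psi}\otimes(P_j-u)\Psi\big)
+\int n\Big(\frac{\eps^2}4\Delta\dv u-D_tQ-D_t\Phi\Big)+\int\rho u\cdot\nabla\Phi .
\]
From $D_t\zeta=-\frac12\dv u$ and $Q=-\frac12\eps^2(\Delta\zeta+|\nabla\zeta|^2)$ we obtain
\[
\frac{\eps^2}4\Delta\dv u-D_tQ=-\eps^2\big\{\dv(S\nabla\zeta)+S:\nabla\zeta\otimes\nabla\zeta\big\}.
\]
This is precisely the term which turns $P_j-u$ into $\Pi_j$. So we have the exact balance
\begin{align}
\frac{dE}{dt}=&-\frac1N\sum_j\int\nabla u(x_j):\re(\overline{\Pi_j\Psi}\otimes\Pi_j\Psi)+\pa{V_T^u}+\mathcal S_3\nonumber\\
&-\int nD_t\Phi+\int\rho u\cdot\nabla\Phi-\int\Gamma\cdot(J-nu).\label{dE}
\end{align}
Here $\mathcal S_3$ is the three-particle virial. It is obtained from $\mathcal V_3$ by applying $\sum_ju(x_j)\cdot\nabla_j$ to the potential. We estimate the terms in turn.

\emph{Self-consistent field.} The contact part of $\Phi$ contributes
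\begin{equation}\label{contact}
g\int\rho n\dv u-\frac g2\int\rho^2\dv u .
\end{equation}
In the dipolar part we replace $K_T$ by $w_{\rm far}$, with error $O(\delta)$ by Eq.~\eqref{small}. The continuity equation gives $D_t(w_{\rm far}*\rho)(x)=\int w^u_{\rm far}(x,y)\rho(y)dy$. So this part combines with $\lambda\pa{w^u_{\rm far}}$ into $\lambda\mathcal F[w_{\rm far}^u]$. Both this term and $\lambda\pa{w^u_{\rm mid}}$ are $O(\mathcal G)$, by Lemma~\ref{tail} and Eq.~\eqref{coer}.

\emph{Three-particle interaction.} Suppose $V_3\not\equiv0$. By translation invariance, $|\mathcal S_3|$ is bounded by a constant times $N^{-2}\sigma^{-3}$ times the mean number of triples of diameter at most $\sigma$. Every member of such a triple has $s_j\le\sigma$.

Divide space into cells whose side is a small fixed multiple of $\sigma$, so that $V_3\gtrsim1$ for any three particles in one cell. Let $p$ be the number of particles with $s_j\le\sigma$ in a given cell. The number of triples is $O(\sum p^3)$, and $p^3\lesssim\binom p3+p$. The first term is controlled by $\mathcal V_3$, and the second by $\langle\mathcal C\rangle$. Hence $\mathcal S_3=O(\mathcal G)$.

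\emph{Pairs that are not isolated.} In $\pa{V_\ell^u}$ we replace $u(x_i)-u(x_j)$ by $Mr_{ij}$, with $M=\nabla u(y_{ij})$. By Eq.~\eqref{ap} the error is $O(\ell)$. Lemma~\ref{crowd} then gives $\pa{(1-\chi)Mr\cdot\nabla V_\ell}=O(\mathcal G)$.

\emph{Isolated pairs.} We introduce the correction
\begin{equation}
\mathcal A=\frac1N\sum_{i<j}\int\chi_{ij}\,Y(r_{ij})\cdot\re\big(\bar\Psi\,(-i\eps\nabla_{r_{ij}})\Psi\big),
\end{equation}
where $Y$ is built from $M=\nabla u(y_{ij})$. Since $|Y|\lesssim\sigma$, we have $\mathcal A=O(\sigma)$. Equation \eqref{mom} applies to $\mathcal A$, because the corresponding field and its divergence $\sum\chi_{ij}\dv_rY$ are Lipschitz. In pair coordinates,
\[
\nabla_i\otimes\nabla_i+\nabla_j\otimes\nabla_j=2\nabla_r\otimes\nabla_r+\tfrac12\nabla_y\otimes\nabla_y .
\]
Keeping the terms which involve only $r_{ij}$, we get
\begin{equation}\label{dA}
\frac{d\mathcal A}{dt}=\frac{\eps^2}N\sum_{i<j}\int\chi_{ij}\Big\{2\partial_aY_b\re(\partial_a\bar\Psi\partial_b\Psi)+\tfrac12\nabla\dv Y\cdot\nabla\nu-\sigma\nu Y\cdot\nabla V_\ell\Big\}+O(\delta).
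\end{equation}
The omitted terms are of three kinds.

(i) The terms with $\partial_tM$ and $\nabla V_{\rm ext}$ are $O(\sigma)$.

(ii) Derivatives with respect to $y_{ij}$, or to the nearest third particle, act only on $\chi_{ij}$ and $M$. They give a factor $O(1/R)$. Each particle occurs in boundedly many of these terms, because isolated pairs are separated and the third particle matters only when $D_{ij}\le2R$. The terms containing $Y$ are thus $O(\sigma/R)$. Those containing $\dv Y$ are $O(\sqrt{\sigma\ell}/R)$, by the Schwarz inequality and Eq.~\eqref{ap}.

(iii) Neither $V_3$ nor the core of a third particle acts on an isolated pair. The dipolar tails contribute at most a constant times
\[
\sigma N^{-2}\sum_k\ \sum_{i:\chi_i>0}(\ell+|r_{ik}|)^{-4}\lesssim\frac{\sigma}{N\ell^4},
\]
again because isolated pairs are separated.

By Eq.~\eqref{scales}, all three kinds are $O(\delta)$.

Now subtract Eq.~\eqref{dA} from Eq.~\eqref{dE}, and use Eq.~\eqref{kin} with $S=\nabla u$. The term with $\Theta_j$ is $O(\mathcal X)$. The remaining terms from isolated pairs form the left-hand side of Eq.~\eqref{virial}, multiplied by $-\chi_{ij}\eps^2/N$. We replace it by the right-hand side, which has three terms.

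The field $u-i\eps\nabla\zeta$ is Lipschitz, so
\[
-i\eps\gamma=\tfrac12(G_{ij}-G_{ji})\Psi+O(\ell|\Psi|).
\]
The term quadratic in $\gamma$ is therefore $O(\mathcal X+\ell^2)$. By Eq.~\eqref{Xi} and the Schwarz inequality, the term with $\nabla\Xi$ is $O(\mathcal X+\ell^2+\sigma/N\ell^4)$.

In the last term, $|Z\cdot\nabla U|\lesssim\ell^{-3}$ and
\[
-\int Z\cdot\nabla U=\int U\dv Z=g\tr M+O(\sigma/\ell).
\]
By Eq.~\eqref{soft}, this term contributes $-\pa{\chi\,U_0\dv u(y_{ij})}+O(\delta)$. Together with Eq.~\eqref{contact} it gives $-W[\dv u]$. This is the point at which the microscopic stress is identified with the pressure $g\rho^2/2$.

The term with $\Gamma$ is $O(\mathcal G+\sup|\Gamma|^2)$, by Eq.~\eqref{obs}. Collecting everything,
\begin{equation}
\frac d{dt}(E-\mathcal A)=-W[\dv u]+O(\mathcal G+\sup|\Gamma|^2).
\end{equation}
The functional $W[\alpha]$ is linear in $\alpha$. Lemma~\ref{W} with $\alpha=\sup|\dv u|\pm\dv u$ therefore gives $|W[\dv u]|\lesssim\mathcal G$. Integrating in time and using Eq.~\eqref{coer}, we find
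\[
\mathcal G(t)\lesssim|E(0)|+\delta+\sup|\Gamma|^2+\int_0^t\mathcal G(t')\,dt' .
\]
Gronwall's inequality and Eqs.~\eqref{coer} and \eqref{obs} now give Eq.~\eqref{main}. This proves the theorem. \qed

By Eq.~\eqref{coer}, the same bound holds for $\langle\|\hat\rho-\rho\|_2^2\rangle$. So the coarse-grained concentration is close to $\rho$ in a typical single measurement, and not only on average.

\section{Initial states and dispersion of collective excitations}\label{init}

We use Jastrow states, estimated in the standard way by removing particles from the norm \cite{Dyson,LSY}.

\begin{lemma}\label{trial}
Let $\varphi$ be smooth, with $\|\varphi\|_2=1$, $|\varphi|\lesssim1$ and $\|\Pi\varphi\|_2\lesssim1$. The normalized state $\Psi\propto\prod_j\varphi(x_j)\prod_{i<j}F(r_{ij})$ satisfies
\[
|E|\lesssim\|\Pi\varphi\|_2^2+\big\||\varphi|^2-\rho\big\|_2^2+\delta .
\]
\end{lemma}

\begin{proof}
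Let $Z_p$ be the squared norm of the unnormalized product for $p$ particles. We have $0<F\le1$ and $\int(1-F^2)\lesssim\sigma\ell^2$. Hence, for $p<N$,
\[
Z_{p+1}\ge Z_p\big(1-O(N\sigma\ell^2)\big)\ge Z_p\big(1-O(\delta)\big).
\]
Dropping the factors $F$ that involve one, two or three given particles, we see that the corresponding marginals of $\nu$ are at most $(1+O(\delta))\prod|\varphi(x_j)|^2$. Since $n$ and $|\varphi|^2$ both have integral one, $\|n-|\varphi|^2\|_1\lesssim\delta$. Young's inequality then gives
\[
W[1]\le\tfrac g2\big\||\varphi|^2-\rho\big\|_2^2+O(\delta).
\]

Next, $\Pi_j\Psi=\Psi_j-i\eps\sum_k\beta(r_{jk})\Psi$. Here $\Psi_j$ is $\Psi$ with $\varphi(x_j)$ replaced by $(\Pi\varphi)(x_j)$, and $\|\Psi_j\|\lesssim\|\Pi\varphi\|_2$. For an isolated pair, $G_{jk}\Psi=\Psi_j$. So
\[
\tr\Theta_j\lesssim|\Psi_j|^2+\eps^2\nu\Big\{\sum_k(1-\chi_{jk})|\beta(r_{jk})|^2+\sum_{k\ne l}|\beta(r_{jk})||\beta(r_{jl})|\Big\}.
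\]
We have $\int|\beta|^2\lesssim\sigma$ and $\int|\beta|\lesssim\sigma\ell$. For a close pair, $\chi_{jk}<1$ requires a third particle within $2R$ of the midpoint. By the bound on the three-particle marginal, the two sums contribute $O(NR^3)$ and $O(N\sigma\ell^2)$. In the same way, $\pa{(1-\chi)v^\sigma}\lesssim NR^3$ and $\mathcal V_3\lesssim\eta$.

Thus $\mathcal X\lesssim\|\Pi\varphi\|_2^2+\delta$. The same estimates without the weights $\chi$ give $\mathcal T\lesssim1$, so Eq.~\eqref{coer} applies and completes the proof.
\end{proof}

For a potential flow $u=\nabla\phi$ with periodic $\phi$, take $\varphi=\sqrt\rho\,e^{i\phi/\eps}$. Then $\Pi\varphi=0$. The right-hand side of Eq.~\eqref{main} is $O(\eta^{1/80})$ for solutions of the QHD equations. It is $O(\eta^{1/80}+\eps^4)$ for solutions of the Euler equations without the Bohm potential.

For a general $u$ and small $\eps$, divide the torus into cubes of side $h\simeq\eps^{1/3}$. In the cube with centre $x_\Lambda$, take $\varphi\propto\sqrt\rho\,e^{iu(x_\Lambda)\cdot x/\eps}$, cut off smoothly in a boundary layer of thickness $h^3$. Then
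\[
\|\Pi\varphi\|_2^2\lesssim h^2+\eps^2h^{-4},\qquad \big\||\varphi|^2-\rho\big\|_2^2\lesssim h^2 .
\]
So every smooth vacuum-free solution of the dipolar Euler equations, with or without vorticity, is realized by the quantum dynamics with squared error $O(\eta^{1/80}+\eps^{2/3})$.

Linearizing Eqs.~\eqref{qhd} about the uniform state and restoring units gives the familiar spectrum \cite{Lahaye}
\begin{equation}
\omega^2=\frac{\hbar^2p^4}{4m^2}+\frac{4\pi\hbar^2n_0p^2}{m^2}\Big\{a_s+\lambda r_0\Big(\cos^2\vartheta-\frac13\Big)\Big\}.
\end{equation}
Here $p$ is the wave number and $\vartheta$ is the angle between the wave vector and the dipoles. The theorem shows that the many-particle dynamics carries these anisotropic waves, together with their nonlinear corrections. This applies to wavelengths comparable with $L$, over a fixed number of periods, when the relative amplitude is large compared with $\eta^{1/160}$.

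The coupling constant is not the Born value $\int V$ of Ref.~\cite{Andreev}. Green's identity for $f$ and $f_0$ gives
\[
g=\int vf_0+\lambda\lim_{r\to\infty}\int_{|x|<r}wff_0,\qquad \int vf_0<\int v .
\]
Ref.~\cite{Andreev} includes a contact part in the dipolar Hamiltonian. When this part is smeared and included in $w$, it changes only $g$, and it enters with the weight $ff_0$.

\section{Conclusion}

We have closed the QHD equations of a dilute dipolar Bose gas, starting from the many-particle Schr\"odinger equation with a fixed potential. The short-range stress, including the kinetic energy of the pair correlations, acts as the pressure $2\pi\hbar^2a_sn^2/m$, where $n$ is now the physical concentration. The dipolar tail acts as a self-consistent field. The error vanishes with the gas parameter, uniformly in the size of the system. A fixed three-particle repulsion changes the equations by no more than this error.

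The result has limits. The constant $\lambda_0$ is not computed, and we do not reach the whole range of dipole moments for which the gas is expected to be stable. The core is smooth, the dipoles keep their direction, and the hydrodynamic solution must remain smooth and free of vacuum. The exponent $1/80$ is not optimal. The terms of third order in the interaction radius and the Lee--Huang--Yang correction are smaller than our error, so the theorem does not test them.

\end{document}
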